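\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fr}{\mathfrak r}
\newcommand{\cP}{\mathcal P}
\newcommand{\Ric}{\mathrm{Ric}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\dv}{div}
\title{\textbf{The classification of generalized K\"ahler BHE threefolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to covering, all compact generalized K\"ahler threefolds on which both Bismut Ricci forms vanish. Besides K\"ahler Ricci-flat and Bismut-flat structures, there are two kinds. In horizontal rank one the universal cover is $\R\times\sharp_n(S^2\times S^3)$ with $n\in\{1,2,3,5,7,8,9\}$, and the structures correspond to K\"ahler classes on orbifolds attached to seven Kodaira fibres. In horizontal rank two they correspond to optimal transport maps between two unbounded polygons. We prove existence for all admissible data. This gives infinitely many diffeomorphism types of simply connected Bismut--Hermitian--Einstein threefolds. We also find generalized K\"ahler structures on $S^3\times S^3$ with exactly one vanishing Bismut Ricci form.
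\end{abstract}

\tableofcontents

\section{Introduction}

A pluriclosed Hermitian metric whose Bismut Ricci form vanishes is called \emph{Bismut--Hermitian--Einstein} (BHE) \cite{GFJS}. By \cite{ABLS}, compact non-K\"ahler BHE threefolds are governed by a transverse K\"ahler surface of positive scalar curvature, and few of them are known. Beyond the Bismut-flat ones, there are explicit examples on $S^3\times S^3$ and $S^1\times S^2\times S^3$ \cite{ALL,PR}. A gluing construction \cite{ALLR} gives examples on $S^1\times\sharp_9(S^2\times S^3)$ and on
\[
 M_n:=n(S^2\times S^4)\,\sharp\,(n+1)(S^3\times S^3)
\]
for $n=3,5$.

A generalized K\"ahler structure $(I,J,g)$ is a pair of pluriclosed structures with the same metric and opposite Bismut torsions \cite{Gu}. It is \emph{GKBHE} if both are BHE. Brienza \cite{Br} attached to a compact GKBHE manifold its \emph{horizontal rank} $r\in\{0,1,2\}$, and showed that $r=0$ is the K\"ahler case. For threefolds with $r=1$ she reduced the structure to a transverse K\"ahler metric and a function $F\ge0$ such that
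\begin{equation}\label{eq:F}
 I\grad F\ \text{is holomorphic},\qquad \rho=-dd^c\log F\quad\text{on }\{F>0\}.
\end{equation}
Her main theorem lifts any solution of \eqref{eq:F} with positive scalar curvature, on a compact orbifold with a suitable torus orbibundle, to a GKBHE threefold. It does not say which orbifolds carry a solution. One family, on $S^1\times\sharp_5(S^2\times S^3)$, is announced in \cite{Br} as the outcome of a gluing argument, and the case $r=2$ is left open there. We settle both ranks.

\begin{thm}\label{thm:main}
Let $(M,I,J,g)$ be a compact connected non-K\"ahler GKBHE threefold. Up to homothety and the sign of $J$, its universal cover belongs to exactly one of the following families.
\begin{enumerate}
\item[(0)] $\mathrm{SU}(2)\times\R^3$, with $g$ bi-invariant, $I$ left-invariant and $J$ right-invariant.
\item[(1)] $\R\times\sharp_n(S^2\times S^3)$ with $n\in\{1,2,3,5,7,8,9\}$. Here $r=1$. The structure is determined by one of the orbifolds $S$ of Section~\ref{sec:models}, a ray in its K\"ahler cone, and a sign.
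\item[(2)] $M_{k+l-2}$ with $k,l\ge1$. Here $r=2$. The structure is determined by $k$, $l$, the $k+l$ real parameters of Section~\ref{sec:data}, and two signs.
\end{enumerate}
Conversely, every choice of these data is realized by a compact GKBHE threefold.
\end{thm}

In particular, $M_n$ carries a BHE structure for every $n\ge0$. To our knowledge, only finitely many diffeomorphism types of simply connected non-K\"ahler compact BHE threefolds were known before.

\medskip\noindent\textbf{Horizontal rank one.}
The orbifolds in case (1) are built from the isotrivial elliptic surfaces over $\C$ with a single singular fibre, of type $II$, $III$, $IV$, $I_0^*$, $IV^*$, $III^*$ or $II^*$. On them, \eqref{eq:F} is unobstructed.

\begin{thm}[cf.~Proposition~\ref{prop:positive} and Theorem~\ref{thm:exist1}]\label{thm:B}
On a compact connected K\"ahler orbifold surface, every solution of \eqref{eq:F} with nonconstant $F$ has positive scalar curvature. On each orbifold of Section~\ref{sec:models}, every K\"ahler class contains a circle-invariant solution with $F$ a Hamiltonian of the circle action, unique up to the $\C^*$-action.
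\end{thm}

The first assertion removes the curvature hypothesis from the main theorem of \cite{Br}. For the second we solve a Monge--Amp\`ere equation that degenerates along $\{F=0\}$. The $\C^*$-action supplies barriers, and near $\{F=0\}$ a change of variables makes the equation uniformly elliptic.

\medskip\noindent\textbf{Horizontal rank two.}
In case (2) a four-torus acts, and the structure is encoded by a map between two polygons that transports one exponential measure to another. The main task is to prove boundary regularity for this map. The construction has one more parameter than the GKBHE condition allows, and this answers a question raised in \cite[Section~3.3]{Br}.

\begin{thm}[cf.~Theorem~\ref{thm:exist2} and Example~\ref{ex:S3}]\label{thm:C}
Every $M_n$, including $M_0=S^3\times S^3$, carries a generalized K\"ahler structure with $\rho^{B,I}=0$ and $\rho^{B,J}\ne0$.
\end{thm}

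\noindent\textbf{Further remarks.}
The local model of Section~\ref{sec:local} is close to the correspondence between toric generalized K\"ahler--Ricci solitons and steady K\"ahler--Ricci solitons in \cite{ABSU}, and to the split-signature description of optimal transport in \cite{KMW}. Varying the plane $\fl$ in that model is the $O(d,d)$ deformation familiar in physics \cite{HS}. Our BHE metrics on $S^3\times S^3$ may overlap with those of \cite{ALL,PR}. Resolving quotients of Bismut-flat geometries is the idea behind \cite{ALLR} and the announcement in \cite{Br}; our proofs use no gluing analysis and reach all classes. Theorem~\ref{thm:main} concerns universal covers. We do not list the deck groups, nor the isomorphisms between members of a family.

\section{Conventions, notation and standard definitions}

\begin{itemize}
\item As in \cite{Br}, $\omega=g(I\cdot,\cdot)$, $d^c=i(\bar\partial-\partial)$, $\Delta=\dv\grad$ and $H=-d_I^c\omega_I$. The Bismut connections of $I$ and $J$ are $\nabla^\pm=\nabla\pm\frac12g^{-1}H$.
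\item On a K\"ahler surface, $R$ is the scalar curvature, $\rho$ is the Ricci form, and $\tr_\omega\alpha=2\alpha\wedge\omega/\omega^2$. Thus $\Delta\varphi=\tr_\omega dd^c\varphi$.
\item A holomorphic Killing field $K$ has Hamiltonian $\mu$ if $Z:=-IK=\grad\mu$. Then $\mathcal L_Z\omega=dd^c\mu$. For invariant $\varphi$, the form $\omega_\varphi=\omega+dd^c\varphi$ has Hamiltonian $\mu_\varphi=\mu+Z\varphi$.
\item We use two standard facts without comment. A bounded solution of a uniformly elliptic equation in divergence form, defined off a submanifold of codimension at least two, is a weak solution across it, and so is H\"older continuous. A smooth rotation-invariant function is a smooth function of the squared radius, with estimates.
\end{itemize}

\section{Preliminaries and general setting}

\subsection{GKBHE structures}
Let $M$ be a compact connected non-K\"ahler GKBHE threefold with soliton potential $f$. Put $V_I=\frac12(\theta_I^\sharp-\grad f)$ and $V_J=\frac12(\theta_J^\sharp-\grad f)$, where $\theta_I,\theta_J$ are the Lee forms. We scale $g$ so that $|V_I|=|V_J|=1$, and set
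\[
 \fl=\operatorname{span}\{V_I,IV_I\},\qquad \fr=\operatorname{span}\{V_J,JV_J\},\qquad r=\max_M\dim(\fl+\fr)-2 .
\]

\begin{prop}[{\cite{ABLS}, \cite[Sections 3 and 4]{Br}}]\label{prop:known}
\
\begin{enumerate}
\item $\Ric+\nabla^2f=\frac14H^2$. The fields in $\fl+\fr$ commute and preserve $g,I,J,f$. Those in $\fl$ are $\nabla^+$-parallel and those in $\fr$ are $\nabla^-$-parallel.
\item Let $\eta,\eta_I$ be dual to $V_I,IV_I$. Then $g=\eta^2+\eta_I^2+e^fg_K$, where $g_K$ is a K\"ahler metric transverse to $\fl$. It satisfies $R=8e^f$ and $d\eta_I=-\frac12\rho$, and $d\eta$ is primitive.
\item $r\in\{1,2\}$. If $r=1$, then $\nabla V_I=0$ and $V_J=cV_I$ with $c=\pm1$. In that case choose the sign of $J$ so that $I,J$ induce the same orientation, and put $b=g(IV_I,JV_I)$. Then $F=e^{-f}(1+b)$ solves \eqref{eq:F}, and with respect to $g_K$,
\begin{equation}\label{eq:b}
 JV_I=b\,IV_I-\tfrac12I\grad F,\qquad \Delta F=-8b,\qquad |dF|^2=4F(1-b).
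\end{equation}
Moreover, $J$ is determined by $g,I,F$ and $c$.
\end{enumerate}
\end{prop}

\begin{thm}[{\cite[Theorem 1.3]{Br}}]\label{thm:Br}
Let $(S,g_K)$ be a compact connected K\"ahler orbifold surface with $R>0$, and let $F\ge0$, $F\not\equiv0$, solve \eqref{eq:F}. Let $M\to S$ be a principal $T^2$-orbibundle with smooth total space and connection forms satisfying $d\eta=0$, $d\eta_I=-\frac12\rho$. For each $c=\pm1$, the metric $\eta^2+\eta_I^2+\frac R8g_K$ belongs to a GKBHE structure on $M$ with $r=1$ and $V_J=cV_I$.
\end{thm}

By \cite[Section 5.1]{Br}, every solution of \eqref{eq:F} on a surface satisfies the following local identities, whatever the sign of $R$. Here $\kappa$ is a constant.
\begin{equation}\label{eq:id}
\begin{gathered}
 \Delta F=\kappa-RF,\qquad |dF|^2=\kappa F-\tfrac12RF^2,\\
 2\Ric(\grad F)=R\grad F+F\grad R,\qquad \tfrac12dd^cR\wedge\omega=\rho\wedge\rho .
\end{gathered}
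\end{equation}

\subsection{The universal cover}

\begin{prop}\label{prop:cover}
One of the following holds for the universal cover $\tilde M$.
\begin{enumerate}
\item[(0)] It is as in case (0) of Theorem~\ref{thm:main}.
\item[(1)] $r=1$ and $\tilde M=\R\times N$, with $N$ compact and $V_I$ tangent to $\R$.
\item[(2)] $r=2$ and $\tilde M$ is compact.
\end{enumerate}
\end{prop}
\begin{proof}
Since $\Ric+\nabla^2f\ge0$, Lichnerowicz's splitting theorem (see \cite[Section 6]{WW}) gives $\tilde M=\R^m\times N$, with $N$ compact and $f$ constant along $\R^m$. A constant field $e$ on $\R^m$ has $H^2(e,e)=0$, so it is parallel for both $\nabla^\pm$.

Suppose that some such $e$ is not a multiple of $V_I$. Then $e\notin\fl$, because $de^\flat=0$ while $d\eta$ is primitive and $d\eta_I$ is not. As in \cite[Section 2]{PR}, the holonomy of $\nabla^+$ lies in $\mathrm{SU}(3)$ and fixes $V_I$ and $e$, so it is trivial. By \cite{WYZ}, $\tilde M$ is then a Lie group with bi-invariant $g$ and left-invariant $I$. The field $J$ is $\nabla^-$-parallel, hence right-invariant. The group is neither compact nor abelian, so it is $\mathrm{SU}(2)\times\R^3$. The same argument applies with $V_J$ in place of $V_I$.

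Otherwise, either $m=1$ and $V_J=\pm V_I$ is tangent to $\R$, or $m=0$. In the latter case there are no parallel fields, so $r=2$.
\end{proof}

\subsection{Two consequences of the transverse equation}

\begin{lem}\label{lem:D}
Let $F\ge0$ solve \eqref{eq:F} with $\kappa>0$. Then $D=\{F=0\}$ is empty or a flat complex curve. Moreover $\rho|_D=0$, and $\nabla^2F=\frac\kappa2g$ on the normal bundle of $D$.
\end{lem}
\begin{proof}
At a zero of $F$, \eqref{eq:id} gives $(\nabla^2F)^2=\frac\kappa2\nabla^2F$ and $\Delta F=\kappa$. So $\nabla^2F$ has rank two. Thus $D$, a union of components of the zero set of $I\grad F$, is a totally geodesic complex curve. Linearizing the third identity in \eqref{eq:id} shows that $\Ric=R/2$ on the normal plane. Hence $\rho|_D=0$.

Write $F=|w|^2e^\chi$, with $w$ a holomorphic coordinate that linearizes the flow of $I\grad F$. Along $D$, the function $e^\chi$ is a constant multiple of $|\partial_w|^2$. So the normal bundle has curvature form $-\frac12dd^c\chi|_D=\frac12\rho|_D=0$. Since $\rho|_D$ is the sum of this form and the Ricci form of $D$, the curve is flat.
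\end{proof}

\begin{prop}\label{prop:positive}
If $F\ge0$ is a nonconstant solution of \eqref{eq:F} on a compact connected K\"ahler orbifold surface, then $R\ge2\kappa/\max F>0$.
\end{prop}
\begin{proof}
Let $\mathcal C$ be the set of critical points of $F$ at which $F>0$. On $\mathcal C$ we have $R=2\kappa/F$ and $\Delta F=-\kappa$. At a maximum of $F$ the Hessian is nonzero, because $I\grad F$ is a nontrivial Killing field. Hence $\kappa>0$.

View $\Ric$ as a Hermitian $2\times2$ matrix of trace $R/2$. The last identity in \eqref{eq:id} reads $\Delta R=4\det\Ric$, and $\det\Ric=-\Ric(\Ric-R/2)$ by Cayley--Hamilton. Applying this to $\grad F$ and using the third identity, we get
\[
 |dF|^2\Delta R+RF\langle dF,dR\rangle+F^2|dR|^2=0 .
\]
Near $\{F=0\}$ we have $|dF|^2\ge\kappa F/2$. So $|\Delta R|\le C|dR|$ locally on the complement of $\mathcal C$. By the strong maximum principle, $R$ attains its minimum on $\mathcal C$.
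\end{proof}

\subsection{Weighted Monge--Amp\`ere equations}
The next two statements are known in various forms \cite{Zhu,BWN,HL}, and the use of $|\mu|^2$ below is also recorded in \cite{JP}. We prove the versions we need. Let a torus act on a K\"ahler orbifold surface with form $\omega_0$ by holomorphic isometries, with moment map $\mu$. For invariant $\varphi$ with $\omega_\varphi>0$, consider
\begin{equation}\label{eq:weighted}
 \log(\omega_\varphi^2/\omega_0^2)=h+W(\mu_\varphi),
\end{equation}
where $h$ is smooth and invariant.

\begin{lem}\label{lem:C2}
Let $\varphi$ solve \eqref{eq:weighted} near a compact set $\mathcal C$. Assume that $\mu_\varphi(\mathcal C)$ lies in a fixed compact set near which $W$ is smooth. Then $\tr_{\omega_0}\omega_\varphi$ on $\mathcal C$, and all derivatives of $\varphi$ on compact subsets of its interior, are bounded in terms of the data, $\sup_{\mathcal C}|\varphi|$ and $\sup_{\partial\mathcal C}\tr_{\omega_0}\omega_\varphi$.
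\end{lem}
\begin{proof}
Let $\cP=\Delta_\varphi-\sum W_aZ_a$ be the linearized operator. Put $\lambda=\tr_{\omega_0}\omega_\varphi$ and $\lambda'=\tr_{\omega_\varphi}\omega_0$. These are comparable and bounded below, since the volume forms are comparable. The Aubin--Yau inequality gives
\[
 \Delta_\varphi\log\lambda\ge\lambda^{-1}\Delta_0\bigl(W(\mu_\varphi)\bigr)-C\lambda'-C .
\]
We have $\Delta_0\mu^a_\varphi=\tr_{\omega_0}\mathcal L_{Z_a}\omega_\varphi=Z_a\lambda+O(\lambda)$ and $|d\mu_\varphi|_0^2\le\lambda|d\mu_\varphi|^2_\varphi$. Therefore
\[
 \cP\log\lambda\ge-C|d\mu_\varphi|_\varphi^2-C\lambda'-C .
\]
Applying $Z_a$ to \eqref{eq:weighted} and using $Z_a\mu_\varphi^b=Z_b\mu_\varphi^a$ gives $\cP\mu_\varphi^a=O(1)$. So $\cP|\mu_\varphi|^2\ge2|d\mu_\varphi|_\varphi^2-C$. Also $\cP\varphi\le C-\lambda'$. For large $A$ it follows that
\[
 \cP\bigl(\log\lambda+A|\mu_\varphi|^2-A\varphi\bigr)\ge\lambda'-C ,
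\]
and the maximum principle bounds $\lambda$.

Now $\varphi$ is bounded in $C^{1,\alpha}_{\rm loc}$, so the right side of \eqref{eq:weighted} is H\"older. A H\"older volume form and a Laplacian bound give a $C^{2,\alpha}$ bound \cite{Wa}. Schauder estimates finish the proof.
\end{proof}

\begin{cor}\label{cor:CY}
If the orbifold is compact and $W$ is smooth near the moment polytope, then \eqref{eq:weighted} has a smooth solution after a constant is added to $h$.
\end{cor}
\begin{proof}
Replace the right side by $t(h+W(\mu_\varphi))+c_t$, for $t\in[0,1]$. The operator $\cP$ has index zero. By the maximum principle, its kernel consists of the constants and its image does not contain $1$. This gives openness. The image of $\mu_\varphi$ is the fixed polytope, so $c_t$ and the volume ratio are bounded. Yau's $C^0$ estimate and Lemma~\ref{lem:C2} give closedness.
\end{proof}

\section{GKBHE $3$-folds: the horizontal rank $1$ case}

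\subsection{The model surfaces}\label{sec:models}
Let $k\in\{2,3,4,6\}$, $\epsilon=e^{2\pi i/k}$ and $d\in\{1,k-1\}$. Let $E$ be an elliptic curve on which $\zeta\mapsto\epsilon\zeta$ acts, and let $\Z_k$ act on $\C\times E$ by $(v,\zeta)\mapsto(\epsilon v,\epsilon^{-d}\zeta)$. Denote by $X$ the relatively minimal smooth model of the elliptic fibration
\[
 v^k:(\C\times E)/\Z_k\to\C .
\]
Its central fibre has $n$ components and the following Kodaira type \cite[Chapter V]{BHPV}.
\[
\begin{array}{c|ccccccc}
(k,d)&(6,5)&(4,3)&(3,2)&(2,1)&(3,1)&(4,1)&(6,1)\\\hline
\text{type}&II&III&IV&I_0^*&IV^*&III^*&II^*\\
n&1&2&3&5&7&8&9
\end{array}
\]
The surface $X$ retracts onto this fibre, so it is simply connected with $H_2(X)=\Z^n$. Put $w=v^{-d}$. The form $\Omega=d(1/w)\wedge d\zeta$ extends to a nowhere vanishing holomorphic form on $X$. Scaling $v$ defines a $\C^*$-action on $X$. We normalize its generators as $K=\partial_{\arg w}$ and $Z=|w|\partial_{|w|}$, so that $\mathcal L_Z\Omega=-\Omega$.

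Let $\Z_d\subset\C^*$. Using the chart $(w,\zeta)\in(\C\times E)/\Z_k$, we compactify $X/\Z_d$ to an orbifold
\[
 S=(X/\Z_d)\cup D,\qquad D=\{w=0\}=E/\Z_k .
\]
This is a rational surface with quotient singularities, so it is projective and has K\"ahler classes. For an invariant K\"ahler form on $S$, we write $F$ for the Hamiltonian of $K$ that vanishes on $D$. It is positive on $X$.

Let $\bar X$ be $X$ with the boundary $\{|w|=0\}=(S^1\times E)/\Z_k$ added. Form $N$ from $S^1_\vartheta\times\bar X$ by collapsing the $\vartheta$-circles over $\partial\bar X$. Near the collapsed locus, $|w|e^{i\vartheta}$, $\arg v$ and $\zeta$ are smooth coordinates. Then $N=\partial(D^2\times\bar X)$ is simply connected and spin, with $H_2(N)=\Z^n$. By Smale's classification \cite{Sm}, $N\cong\sharp_n(S^2\times S^3)$.

The field $\xi=\partial_\vartheta+K$ generates a locally free circle action with quotient $\pi:N\to S$, and $\pi^*w=we^{-i\vartheta}$. The form
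\begin{equation}\label{eq:eta}
 \eta_I=d\vartheta+\tfrac12\pi^*d^c\log F
\end{equation}
differs from $d\arg w$ by a smooth form near the collapsed locus. So it is a smooth connection form on $N$. If \eqref{eq:F} holds, then $d\eta_I=-\frac12\rho$.

\subsection{Transverse geometry}

\begin{thm}\label{thm:struct1}
In case (1) of Proposition~\ref{prop:cover}, the flow of $IV_I$ on $N$ is periodic. Its quotient is one of the orbifolds $S$ above. The metric $g_K$ is an invariant solution of \eqref{eq:F} on $S$, and $(N,\eta_I)$ is the model \eqref{eq:eta}.
\end{thm}
\begin{proof}
Put $\xi=IV_I$, $U_\pm=\frac12(IV_I\pm JV_I)$ and $K=\frac14I\grad F$. By \eqref{eq:b}, we have $\kappa=8$ and $U_\pm=\frac12(1\pm b)\xi\mp K$.

\emph{Step 1: an open book.} At a critical point of $F$ with $F>0$, we have $b=1$ and $\Delta F<0$. So $B=\{F=0\}\subset N$ is nonempty. It is connected, because $F$ is Morse--Bott with even indices. It is the zero set of $U_+$. By Lemma~\ref{lem:D} it has codimension two, and $U_+$ rotates its normal bundle with unit speed. Hence $U_+$ has period $2\pi$.

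The form $\beta=\eta_I-\frac12d^c\log F$ is closed on $N\setminus B$. By \eqref{eq:b}, it satisfies $\beta(U_+)=1$ and $\beta(U_-)=0$. As $N$ is simply connected, $H_1(N\setminus B)$ is generated by an orbit of $U_+$. So $\beta=d\vartheta$ for a map $\vartheta:N\setminus B\to\R/2\pi\Z$, and
\[
 N\setminus B=S^1\times X,\qquad X:=\vartheta^{-1}(0).
\]
The closure $X\cup B$ is a retract of $N$, so $X$ is simply connected. Being transverse to $\xi$, it inherits the K\"ahler metric $g_K$, and $U_-$ restricts to $K$ on it.

By \eqref{eq:F}, there is a holomorphic volume form on $X$ with $\omega_K^2=F^2\Omega\wedge\bar\Omega$. From \eqref{eq:b} we get $\dv Z-2Z\log F=-2$. Since $K$ preserves $\Omega\wedge\bar\Omega$, this gives $\mathcal L_Z\Omega=-\Omega$.

\emph{Step 2: periodicity.} By Lemma~\ref{lem:D}, $\eta_I|_B$ is closed and the metric $\eta_I^2+g_K$ on $B$ is flat. Let $G$ be the closure of the group generated by $U_\pm$ in the isometry group of $N$, and let $Y$ lie in its Lie algebra. Then $Y|_B$ is a Killing field of a compact flat manifold, so it is parallel. The closed form $\iota_Y\omega_K$ is exact on $N$ and parallel on $B$, so it vanishes on $B$. Thus $Y-a\xi$ vanishes on $B$ for some constant $a$. A Killing field vanishing on $B$ is a multiple of $U_+$. Hence $\dim G=2$.

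At a maximum of $F$, the field $U_-$ vanishes and $\xi$ does not. So $U_-$ spans an isotropy algebra and generates a circle. Since $\mathcal L_Z\Omega=-\Omega$, its period is $2\pi d$ for an integer $d\ge1$. Therefore $\xi=U_++U_-$ is periodic. The quotient $S$ is a compact K\"ahler orbifold. With $D=B/S^1$, we have $S\setminus D=X/\Z_d$, and $K$ generates a $\C^*$-action on $X$.

\emph{Step 3: the end of $X$.} The Morse--Bott function $F$ on $S$ has even indices. Each of its $2$-cells is attached along a $K$-orbit, which contracts to a point of $D$ in the sublevel set. So $b_1(D)=b_1(S)=0$, and hence $b_1(B)=1$.

Thus the parallel form $\eta_I$ fibres $B$ over a circle, with fibre a flat torus $E$. The return map of $\xi$ is an isometry of $E$ of finite order, and its quotient $D$ has genus zero. It is therefore a rotation of order $k\in\{2,3,4,6\}$, and $B=(S^1\times E)/\Z_k$.

Let $X^\circ\subset X$ be the open set of points that flow to $D$ under $-Z$. It is a holomorphic Seifert $\C^*$-bundle over $D$, with underlying circle bundle $B$. Since $H^1(D,\mathcal O)=0$, the circle bundle determines it. So $X^\circ\cong(\C^*\times E)/\Z_k$, with action $(\epsilon v,\epsilon^{\pm1}\zeta)$ and with $v\to\infty$ at $D$.

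\emph{Step 4: the central fibre.} The sets $\{|v|\ge\delta,\ F\ge\delta\}$ are compact in $X^\circ$. So $v^k$, extended by zero, is continuous on $X$. It is holomorphic by Rad\'o's theorem, and it is proper. The orbit $\{\zeta=0\}$ converges to a fixed point as $v\to0$, which gives a section. There are no $(-1)$-curves, as the canonical bundle is trivial.

A relatively minimal elliptic fibration with a section is determined by its restriction to $\C^*$ \cite[Chapter V]{BHPV}. So $X$ is one of the model surfaces. The ratio of $\Omega$ to the model form is a nowhere zero homogeneous function of $v^k\in\C$, hence constant. The generators $K$ and the integers $d$ therefore agree. Along $D$, the coordinates $(w,\zeta)$ linearize the action, so the orbifolds $S$ agree. Finally, $\beta=d\vartheta$ is exactly \eqref{eq:eta}.
\end{proof}

\section{The converse construction in horizontal rank $1$}

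\begin{thm}\label{thm:exist1}
Let $S$ be as in Section~\ref{sec:models}. Every K\"ahler class on $S$ contains a $K$-invariant K\"ahler form whose Hamiltonian $F$ solves \eqref{eq:F}. It is unique up to the flow $\sigma_t$ of $Z$.
\end{thm}

\subsection{The continuity path}
Start from any invariant K\"ahler form $\omega$ in the class. Near $D$, it differs from the pull-back of $\omega|_D$ by $dd^c\int_{-\infty}^0\sigma_t^*F\,dt$. So there $\omega=\omega_E+dd^c\phi$, with $\omega_E$ flat and $\phi$ smooth.

Let $\chi$ be a cut-off function equal to $1$ near $D$. Replace $\phi$ by the regularized maximum of $\phi+\delta\chi\log|w|^2$ and $\frac12|w|^2-C$, with $\delta$ small and then $C$ large. This gives a K\"ahler form $\omega_0$ in the same class such that, near $D$,
\[
 \omega_0=\omega_E+i\,dw\wedge d\bar w,\qquad F_0=|w|^2 .
\]
For invariant $\varphi$, put $F_\varphi=F_0+Z\varphi$ and
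\[
 \mathcal M(\varphi)=\log\frac{\omega_\varphi^2}{F_\varphi^2\,\Omega\wedge\bar\Omega}.
\]
After scaling $\Omega$, the function $h=\mathcal M(0)$ vanishes near $D$. An invariant metric on $S$ solves \eqref{eq:F} exactly when $\mathcal M$ is pluriharmonic on $X$. As $\mathcal M$ is bounded, this means that it is constant.

The metric $g_0/F_0$ on $X$ is complete and has bounded geometry. Let $C^{j,\alpha}_\delta$ be $F_0^\delta$ times its H\"older space of invariant functions. We solve
\begin{equation}\label{eq:path}
 \mathcal M(\varphi)=(1-t)h,\qquad \varphi\in C^{2,\alpha}_{3/2},\quad \omega_\varphi>0,\quad F_\varphi>0,\qquad t\in[0,1].
\end{equation}
Solutions are smooth on $X$. In the next two lemmas, constants do not depend on $t$.

\begin{lem}\label{lem:C0}
A solution of \eqref{eq:path} satisfies $|\varphi|\le CF_0$ and $C^{-1}F_0\le F_\varphi\le CF_0$.
\end{lem}
\begin{proof}
Put $\varphi_a=\int_0^a\sigma_s^*F_0\,ds$. Then $\omega_{\varphi_a}=\sigma_a^*\omega_0$ and $F_{\varphi_a}=\sigma_a^*F_0$. Hence $\mathcal M(\varphi_a)=\sigma_a^*h-2a$.

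Fix $a>\sup|h|$. The function $\varphi-\varphi_a$ tends to zero at $D$. At a positive maximum we would have $F_\varphi=F_{\varphi_a}$ and $\omega_\varphi\le\omega_{\varphi_a}$. This would give $\mathcal M(\varphi)\le\mathcal M(\varphi_a)<-\sup|h|$, which is impossible. Arguing in the same way from below,
\begin{equation}\label{eq:barrier}
 \varphi_{-a}\le\varphi\le\varphi_a .
\end{equation}

For $x\in X$, the function $\gamma(s)=\varphi_s(x)+\varphi(\sigma_sx)$ has derivative $F_\varphi(\sigma_sx)$, so it is convex. Thus $F_\varphi(x)\le\gamma(1)-\gamma(0)\le CF_0(x)$. By \eqref{eq:barrier}, we also have
\[
 (2a+1)F_\varphi(x)\ge\gamma(0)-\gamma(-2a-1)\ge\int_{-a-1}^{-a}F_0(\sigma_sx)\,ds\ge C^{-1}F_0(x).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:collar}
On a fixed neighbourhood of $D$, the function $|w|^{-4}\varphi$ is a smooth function of $(|w|^2,\zeta)$, with uniform bounds on all derivatives.
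\end{lem}
\begin{proof}
As in LeBrun's ansatz \cite{LeB}, we use $x=F_\varphi$ as a coordinate. By Lemma~\ref{lem:C0}, there is a uniform $x_0$ such that $\{x\le x_0\}$ lies in the region where $\omega_0$ is flat. Put $s=\log|w|$ and $\Phi=\frac12|w|^2+\varphi$. Then $x=\Phi_s$, and \eqref{eq:path} reads
\[
 \Phi_{ss}(1+\Delta_E\Phi)-|\nabla_E\Phi_s|^2=2x^2e^{-2s}.
\]
The Legendre transform $u(x,\zeta)=xs-\Phi$ has $u_x=s$, and satisfies $1-\Delta_Eu=-x^2(e^{-2s})_x$. Differentiating in $x$ gives
\[
 \Delta_Es=\bigl(x^2(e^{-2s})_x\bigr)_x .
\]
Write $e^{-2s}=x^{-1}+\psi$, and regard $\psi$ as a function on $\R^4\times E$ by setting $x=|y|^2$. The equation becomes
\begin{equation}\label{eq:R4}
 \Delta_y\psi+2\dv_E\Bigl(\frac{\nabla_E\psi}{1+|y|^2\psi}\Bigr)=0\qquad\text{for }0<|y|^2\le x_0 .
\end{equation}
Here $1+|y|^2\psi=F_\varphi/F_0$ lies in $[C^{-1},C]$, so the equation is uniformly elliptic. Since $\varphi\in C^{2,\alpha}_{3/2}$, we have $\psi=O(|y|^{-1})$.

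The function $|y|^{-2}$ solves \eqref{eq:R4} with the coefficient frozen. Apply the maximum principle to $\pm\psi-\delta|y|^{-2}$ and let $\delta\to0$. This gives $|\psi|\le\max_{x=x_0}|\psi|\le C$. So $\psi$ solves \eqref{eq:R4} across $y=0$, and the De Giorgi--Nash and Schauder estimates bound all its derivatives. Hence $\psi$ is uniformly smooth in $(x,\zeta)$.

Inverting $|w|^2=x/(1+x\psi)$ shows that $Z\varphi=x-|w|^2$ is $|w|^4$ times a uniformly smooth function of $(|w|^2,\zeta)$. Integrating from $D$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist1}]
The function $\varphi=0$ solves \eqref{eq:path} at $t=0$.

\emph{Openness.} The linearization is
\[
 \cP=\Delta_\varphi-2F_\varphi^{-1}Z:\ C^{2,\alpha}_{3/2}\to C^{0,\alpha}_{1/2}.
\]
The operator $F_0\cP$ is uniformly elliptic for $g_0/F_0$, and $\cP$ is injective by the maximum principle. For the flat model, $\cP|w|^3=-\frac32|w|$. So $\cP F_0^{3/2}\le-F_0^{1/2}$ on some set $\{F_0\le\delta\}$.

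Given $\chi\in C^{0,\alpha}_{1/2}$, solve $\cP u_j=\chi$ on $\{F_0\ge1/j\}$ with zero boundary values. The barrier gives $|u_j|\le C(1+\gamma_j)F_0^{3/2}$, where $\gamma_j=\max_{F_0\ge\delta}|u_j|$. If $\gamma_j$ were unbounded, a subsequence of $u_j/\gamma_j$ would converge to a nonzero element of the kernel. So $\gamma_j$ is bounded, and by Schauder estimates a subsequence of $u_j$ converges to a preimage of $\chi$. Thus $\cP$ is invertible.

\emph{Closedness.} Lemmas~\ref{lem:C0} and~\ref{lem:collar} control $\varphi$ near $D$. Lemma~\ref{lem:C2}, with $W=2\log F$, controls it on the remaining compact set. So \eqref{eq:path} is solvable at $t=1$. By Lemma~\ref{lem:collar}, the solution is smooth on $S$.

\emph{Uniqueness.} Let $\omega$ and $\omega_\varphi$ be two solutions. Pulling back one of them by some $\sigma_t$, we may assume that $\mathcal M$ takes the same constant value on both. Both are flat on $D$ by Lemma~\ref{lem:D}, so we may also assume $\varphi|_D=0$. Taking $\omega$ as the reference form, the proof of \eqref{eq:barrier} applies for every $a>0$. Hence $\varphi=0$.
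\end{proof}

\section{GKBHE $3$-folds: the horizontal rank $2$ case}

\subsection{The local model}\label{sec:local}
Let $\ft$ be a real vector space with a form $(\cdot,\cdot)$ of signature $(2,2)$. Fix the following data.
\begin{itemize}
\item An orthogonal splitting $\ft=\fl\oplus\fr$ into an oriented positive plane and an oriented negative plane.
\item Complementary null planes $\ft_\pm$. We write $\K$ for the involution equal to $\pm1$ on $\ft_\pm$.
\item An immersed surface $Y:\Sigma\to\ft$ whose tangent planes $\Pi_-$ are negative and orthogonal to $\Pi_+:=\K\Pi_-$.
\end{itemize}
Write $\Pi_+=\{v-Av:v\in\fl\}$ with $A:\fl\to\fr$, and put $\alpha(v,v')=-(Av_\fl,v'_\fr)$. On $\Sigma\times\ft$ we define a metric $g$ by declaring the factors orthogonal and setting
\[
 g|_\Sigma=g_\Sigma:=-(dY,dY),\qquad g(v,v')=(v_\fl,v'_\fl)-(v_\fr,v'_\fr)+\alpha(v,v')+\alpha(v',v).
\]
In $\ft$, the $g$-orthogonal complement of $\fl$ is $\Pi_-$, on which $g=-(\cdot,\cdot)$. The complement of $\fr$ is $\Pi_+$, on which $g=(\cdot,\cdot)$. So we obtain orthogonal almost complex structures by setting
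\[
 IW=dY(W),\qquad JW=\K\,dY(W)\qquad(W\in T\Sigma),
\]
and letting $I$ on $\fl$ and $J$ on $\fr$ be the positive rotations. Finally, define $T:\Sigma\to\fl$ and $T':\Sigma\to\fr$ by
\[
 \Delta Y-T\in\Pi_-,\qquad \K\Delta Y-T'\in\Pi_+ .
\]

\begin{prop}\label{prop:local}
The structure $(I,J,g)$ is generalized K\"ahler. We have $\rho^{B,I}=0$ if and only if $T$ is constant, and $\rho^{B,J}=0$ if and only if $T'$ is constant. For $v\in\ft$ and any $I$-unitary frame $\varepsilon_1,\varepsilon_2,\varepsilon_3$,
\begin{equation}\label{eq:trace}
 \textstyle\sum_jg(\nabla^-_{\varepsilon_j}v,I\varepsilon_j)=-(v,T).
\end{equation}
The corresponding trace for $J$ and $\nabla^+$ equals $(v,T')$.
\end{prop}
\begin{proof}
Let $W,W'$ be vector fields on $\Sigma$, and let $v,v'\in\ft$. The Nijenhuis tensor of $I$ vanishes on $(W,W')$ because $dY$ is closed. It vanishes on $\fl$ because $\fl$ is an $I$-invariant space of fields that preserve $I$. So $I$ is integrable.

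Let $H=d\mathcal B$, where $\mathcal B(v,v')=\alpha(v',v)-\alpha(v,v')$, and let $\nabla^\pm=\nabla\pm\frac12g^{-1}H$. Write $\alpha_W$ for the derivative of $\alpha$ along $W$. By the Koszul formula, $\nabla^+_WW'=\nabla^\Sigma_WW'$, the vectors $\nabla^+_Wv$ and $\nabla^+_vW$ lie in $\ft$, the vector $\nabla^+_vv'$ lies in $T\Sigma$, and
\[
 g(\nabla^+_Wv,v')=\alpha_W(v',v),\qquad g(\nabla_v^+W,v')=\alpha_W(v,v').
\]
In particular, $\fl$ is $\nabla^+$-parallel. Differentiating $g(v_\fl,dY(W'))=0$ gives
\begin{equation}\label{eq:sym}
 \alpha_W(v,IW')=-g\bigl(v_\fl,\nabla^2Y(W,W')\bigr),
\end{equation}
which is symmetric in $W,W'$.

This symmetry has two consequences. First, the metric connection $I^{-1}\nabla^+I$ on $T\Sigma$ is torsion-free, so $\nabla^+_WI=0$. Second,
\[
 g(\nabla^+_vIW,W')=-\alpha_{W'}(v,IW)=-\alpha_W(v,IW')=g(I\nabla^+_vW,W'),
\]
so $\nabla^+_vI=0$. Thus $\nabla^+$ is the Bismut connection of $I$.

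Take the unitary frame formed by a unit vector of $\fl$ and an orthonormal frame $e_1,e_2$ of $\Sigma$. The connection form of the determinant bundle is $\mathsf a=\sum g(\nabla^+e_i,Ie_i)$, and $\rho^{B,I}=\pm d\mathsf a$. It vanishes on $T\Sigma$, and $\mathsf a(v)=-(v,T)$ by \eqref{eq:sym}. So $\rho^{B,I}=0$ exactly when $T$ is constant. The frame is invariant, so $\nabla^+_v\varepsilon_j=\nabla^-_{\varepsilon_j}v$. This gives \eqref{eq:trace}.

Now exchange $\fl$ and $\fr$, reverse the sign of $(\cdot,\cdot)$, and replace $Y$ by $\K Y$. This preserves $g$, exchanges $I$ and $J$, and reverses $\mathcal B$. The statements for $J$ follow.
\end{proof}

Write $Y=-\frac12(p+q)$ with $p\in\ft_-$ and $q\in\ft_+$. The conditions on $Y$ say that $(dp,dq)=-2g_\Sigma$ is a symmetric negative definite tensor. So locally $q$ is the gradient of a strictly concave function $u(p)$, in the sense that $du=2(q,dp)$. In linear coordinates $p_i$, we have $g_{ij}=-\frac14u_{ij}$ and $(Y_{ij},\K Y_h)=-\frac18u_{ijh}$. Taking the trace gives
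\begin{equation}\label{eq:mean}
 (\Delta Y,\K\,dY)=\tfrac12\,d\log\det(\partial q/\partial p).
\end{equation}

\subsection{The polygons}\label{sec:data}
Fix integers $k,l\ge1$ and numbers $\lambda_1,\lambda_2>0$. Choose bases $n_0,n_k$ of $\ft_+$ and $m_0,m_l$ of $\ft_-$ such that, for $q=q_1n_0+q_2n_k$ and $p=p_1m_0+p_2m_l$,
\[
 2(p,q)=\langle p,q\rangle:=\lambda_1p_1q_1+\lambda_2p_2q_2 .
\]
Put
\[
 n_j=n_0+\tfrac jk(n_k-n_0),\qquad m_j=m_0+\tfrac jl(m_l-m_0),\qquad \tau=\frac{n_0+m_0}{\lambda_1}+\frac{n_k+m_l}{\lambda_2}.
\]
Let $\Lambda$ be the lattice generated by all the $n_j$ and $m_j$. Consider polygons
\[
 P=\{p:(n_j,p)>c_j,\ 0\le j\le k\},\qquad Q=\{q:(m_j,q)>c_j',\ 0\le j\le l\},
\]
where $c_0=c_k=c_0'=c_l'=0$ and every inequality defines a side. Each polygon is a quadrant with its corner cut off by $k-1$, respectively $l-1$, bounded sides.

Since $\Pi_+=\K\Pi_-$ is the normal plane, \eqref{eq:mean} shows that $\Delta Y+2\tau\in\Pi_-$ if and only if
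\begin{equation}\label{eq:OT}
 e^{-q_1-q_2}\det(\partial q/\partial p)=C\,e^{-p_1-p_2}
\end{equation}
for a constant $C$.

The \emph{parameters} in Theorem~\ref{thm:main}(2) are as follows: the ratio $\lambda_1/\lambda_2$; the $k+l-2$ lengths of the bounded sides; and a positive plane $\fl$ with $\tau\in\fl$ and $\K\tau\perp\fl$. Such a plane is given by a positive line in the Lorentzian plane $\{\tau,\K\tau\}^\perp$, which is one real parameter. The two signs are the orientations of $\fl$ and $\fr$.

\begin{thm}\label{thm:struct2}
Let $M$ be a compact simply connected GKBHE threefold with $r=2$. Then a dense open subset of $M$ is the local model on $\Sigma\times\ft/2\pi\Lambda$, for data as above with $\tau\in\fl$ and $\K\tau\in\fr$. The surface $\Sigma$ is the graph of a diffeomorphism $q:P\to Q$, which is the gradient of a concave function and solves \eqref{eq:OT}.
\end{thm}
\begin{proof}
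\emph{Step 1: the torus.} Let $G$ be the closure of the group generated by $\fl+\fr$, and let $\ft$ be its Lie algebra. For $v,v'\in\ft$, the form $\iota_v\omega_K$ is invariant and exact. So $\omega_K(v,v')$ is constant, and it vanishes at a maximum of the primitive. The orbits are thus transversally isotropic, and $\dim G\le4$. Since $r=2$, we get $\ft=\fl\oplus\fr$.

By \cite{KMP,Oh}, the orbit space $\bar\Sigma$ of an effective $T^4$-action on a closed simply connected $6$-manifold is a polygon. The action is free over the interior $\Sigma$. The isotropy groups are circles over the edges and two-tori over the vertices, and their generators span the lattice of $G$.

\emph{Step 2: the local model.} Define $(\cdot,\cdot)$ to be $g$ on $\fl$ and $-g$ on $\fr$, with $\fl\perp\fr$. Over $\Sigma$, the restriction of $g$ to $\ft$ has the form of Section~\ref{sec:local}, with $\Pi_-$ and $\Pi_+$ the complements of $\fl$ and $\fr$. By isotropy, $I$ maps the normal space of an orbit onto $\Pi_-$. Likewise $J$ maps it onto $\Pi_+$. This defines $\ft$-valued one-forms $\vartheta_I,\vartheta_J$ on $\Sigma$.

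For invariant fields $W,W'$ normal to the orbits, the vanishing of the Nijenhuis tensor reads
\[
 [W,W']^{\rm vert}=-I\,d\vartheta_I(W,W').
\]
So this vector lies in $\ft\cap I\ft=\fl$. By the same argument for $J$, it lies in $\fr$. Hence it is zero. The normal distribution is therefore integrable, and $\vartheta_I=dY$, $\vartheta_J=dY'$ for maps $Y,Y':\Sigma\to\ft$.

The immersions $Y'\pm Y$ have null tangent planes. If $\Upsilon$ is such an immersion, differentiating $(\Upsilon_i,\Upsilon_j)=0$ and permuting indices gives $(\Upsilon_{ij},\Upsilon_h)=0$. A null plane is its own orthogonal, so the tangent plane is constant. This yields fixed complementary null planes $\ft_\pm$ with $Y'=\K Y$, up to translation. We are in the situation of Proposition~\ref{prop:local}, with $T$ and $T'$ constant.

\emph{Step 3: the boundary.} Let $\nu$ be the generator, of period $2\pi$, of the isotropy group of an edge. Both $I$ and $J$ commute with the rotation $\nabla\nu$ of the normal plane. Choose the sign of $\nu$ so that $I=\nabla\nu$ there. Then $J=\delta\nabla\nu$ with $\delta=\pm1$.

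Near a boundary point, let $r_i$ be the radial coordinates of the slice representation. There is one of them at an edge, and two at a vertex. Along the real slice, the fields $\partial_{r_i}$ and $\nu_i/r_i$ are part of a smooth frame. Writing $I$ and $J$ in this frame, we get
\begin{equation}\label{eq:asym}
 dY=\sum\nu_i\frac{dr_i}{r_i}+O(1),\qquad \K\,dY=\sum\delta_i\nu_i\frac{dr_i}{r_i}+O(1).
\end{equation}
So $\K\nu=\delta\nu$ for every edge. We call the edge positive or negative according to the sign of $\delta$.

If $v,v'\in\ft$ vanish at the same point, then $v_\fl=-v_\fr$ and $v'_\fl=-v'_\fr$ as tangent vectors there, so $(v,v')=0$. Adjacent generators therefore span a null plane.

Evaluating \eqref{eq:trace} and its analogue for $J$ on the zero set of $\nu$ gives
\begin{equation}\label{eq:T}
 (T,\nu)=-1,\qquad (T',\delta\nu)=1 .
\end{equation}
The generators span $\ft$, so $T'=\K T$.

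\emph{Step 4: the polygons.} Null planes and negative planes project isomorphically to $\fr$. By \eqref{eq:asym}, the projection $Y_\fr:\Sigma\to\fr$ is a proper local diffeomorphism, hence a diffeomorphism. So $Y(\Sigma)$ is the graph of a strict contraction, and
\begin{equation}\label{eq:mono}
 (p-p',q-q')<0
\end{equation}
for any two distinct points of $\Sigma$. In particular, $p$ and $q$ are injective.

By \eqref{eq:asym}, the map $p$ extends continuously to the positive edges and to the vertices between two of them. It tends to infinity at the rest of the boundary. Along a positive edge, $(dp,dq)$ is bounded and $dq=-2\nu\,dr_1/r_1+O(1)$. Hence $(\nu,p)$ is a constant $c_\nu$ on the edge. Letting $(p',q')$ tend to the edge in \eqref{eq:mono} shows that $(\nu,p)>c_\nu$ on $\Sigma$.

Thus $p(\Sigma)$ is open and closed in the convex polygon $P=\bigcap\{(\nu,p)>c_\nu\}$, so it equals $P$. Since $p$ is injective and $g_\Sigma$ is positive along the edges, the positive edges correspond bijectively to the sides of $P$. In the same way, the negative edges are the sides of $Q=q(\Sigma)$.

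By \eqref{eq:T}, the normals of $P$ lie on an affine line that misses the origin. So $\partial P$ is a single unbounded chain, and the same holds for $\partial Q$. The generators, in cyclic order, are therefore $n_0,\dots,n_k\in\ft_+$ and $m_0,\dots,m_l\in\ft_-$. We have $k,l\ge1$ because they span $\ft$.

Consecutive $n_j$ form a basis of the lattice in $\ft_+$, so the $n_j$ are equally spaced on their line. So are the $m_j$. Adjacency gives $(n_k,m_0)=(n_0,m_l)=0$. The numbers $\lambda_1=2(n_0,m_0)$ and $\lambda_2=2(n_k,m_l)$ are nonzero. They are positive because the $m_j$ are recession directions of $P$. A translation of $Y$ normalizes the constants $c_j,c_j'$. Finally, \eqref{eq:T} gives $T=-2\tau$. This proves \eqref{eq:OT}, $\tau\in\fl$ and $\K\tau\in\fr$.
\end{proof}

\section{The converse construction in horizontal rank $2$}

\begin{thm}\label{thm:exist2}
Let $P,Q$ be as in Section~\ref{sec:data}. There is a unique diffeomorphism $q:P\to Q$ that is the gradient of a concave function and solves \eqref{eq:OT}. For every positive plane $\fl\ni\tau$, and all orientations of $\fl$ and $\fr=\fl^\perp$, the local model of its graph extends to a smooth generalized K\"ahler structure on $M_{k+l-2}$ with $\rho^{B,I}=0$. It has $\rho^{B,J}=0$ if and only if $\K\tau\in\fr$.
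\end{thm}

\subsection{The transport map}
Equation \eqref{eq:OT} says that $q$ pushes the normalized measure $e^{-p_1-p_2}dp$ on $P$ to the normalized measure $e^{-q_1-q_2}dq$ on $Q$. By McCann's theorem \cite{Mc}, exactly one gradient of a concave function $u$ does so. For convex plane domains with smooth densities, bounded above and below on bounded sets, this map is a smooth diffeomorphism \cite[Theorem 1 and the remarks after it]{CF}.

Let $u^*$ be the conjugate function on $Q$. Thus $u(p)+u^*(q)\le\langle p,q\rangle$, with equality on the graph $\Sigma$. Both functions are strictly concave, and increasing in each variable.

\begin{lem}\label{lem:cont}
The functions $u$ and $u^*$ extend continuously to $\bar P$ and $\bar Q$.
\end{lem}
\begin{proof}
Use the norm of $\langle\cdot,\cdot\rangle$. Let $p\in P$, $q=q(p)$ and $\delta=\min\{1,\operatorname{dist}(p,\partial P)\}$. By monotonicity, the ball of radius $\delta/4$ about $p-\frac\delta2q/|q|$ is mapped into $\{|q'|\ge|q|/3\}$. Comparing masses gives
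\[
 |q|\le C\bigl(1+|p|+\log(1/\delta)\bigr).
\]
This bound is integrable up to $\partial P$. The argument for $u^*$ is the same.
\end{proof}

\subsection{Regularity at the boundary}
We first treat the vertex between $n_0$ and $m_l$. The vertex between $n_k$ and $m_0$ is symmetric. Fix $C_0$ larger than the coordinates of all vertices of $P$ and $Q$. For $s>0$ and $t\ge C_0$, put
\[
 \Phi(s,t)=\min_{p_1\ge0}\bigl(\lambda_1p_1s-u(p_1,t)\bigr).
\]
The minimum exists, because $u(p)\le\langle p,q\rangle-u^*(q)$ for $q=(s/2,C_0)$. It is attained at a single point $p_1(s,t)$. The function $\Phi$ is concave and nondecreasing in $s$, with $\Phi_s=\lambda_1p_1$. It is convex and nonincreasing in $t$.

Where $p_1>0$, the pair $(s,t)=(q_1,p_2)$ gives coordinates on $\Sigma$, and $\Phi_t=-\lambda_2q_2$. There \eqref{eq:OT} becomes
\begin{equation}\label{eq:mixed}
 e^s\Phi_{ss}+\gamma\,e^t\Phi_{tt}=0,\qquad \gamma=\frac{\lambda_1}{C\lambda_2}\,e^{p_1-q_2}.
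\end{equation}

\begin{lem}\label{lem:mixed}
We have $p_1(s,t)>0$ for all $s>0$ and $t>C_0$. Put $|z|^2=e^{-s}$ and $|w|^2=e^{-t}$. Then $\Phi$ extends smoothly to a neighbourhood of $0\in\C^2$, and there
\[
 g_\Sigma=-\Phi_{z\bar z}\,(d|z|)^2+\Phi_{w\bar w}\,(d|w|)^2,\qquad \Phi_{z\bar z}<0<\Phi_{w\bar w}.
\]
\end{lem}
\begin{proof}
\emph{Step 1: positivity of $p_1$.} Suppose that $p_1(s_0,t_0)=0$. Then $u$ has a supergradient $(s_0,\sigma)$ at $(0,t_0)$, with $\sigma\ge0$. Every $(s,\sigma)$ with $s\ge s_0$ is also a supergradient there. If $\sigma>0$, one of these lies in $Q$, so it is also the gradient at an interior point. This contradicts strict concavity. So $\sigma=0$, and $u(0,t)$ is a constant $-\Phi_0$ for $t\ge t_0$.

On $\{t>t_0\}$ we then have $\Phi\le\Phi_0$, with equality exactly where $p_1=0$. Equality holds at $s=s_0$, but not everywhere. By convexity in $t$ and monotonicity in $s$, the equality set is $\{s\ge s_*\}$ for some $s_*>0$. As $\Phi$ is locally Lipschitz, \eqref{eq:mixed} is locally uniformly elliptic up to $s=s_*$. Hopf's lemma gives $\Phi_s>0$ at $s=s_*$. This contradicts $\Phi_s=\lambda_1p_1=0$.

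\emph{Step 2: continuity of $\gamma$.} For $s,t\ge C_0$ we have
\[
 u^*(C_0,0)\le\Phi\le-u(0,C_0).
\]
By concavity in $s$ and convexity in $t$, it follows that $p_1\le C/(s-C_0)$ and $q_2\le C/(t-C_0)$. So $\gamma$ is bounded above and below near the origin of $\C^2$, and $p_1\to0$ uniformly as $z\to0$.

Put $U=1-e^{-p_1}$. Multiply \eqref{eq:mixed} by $e^{-p_1}$ and differentiate in $s$. Using $\lambda_1\partial_tp_1=-\lambda_2\partial_sq_2$, we get
\begin{equation}\label{eq:U}
 (e^sU_s)_s+e^t(\gamma U_t)_t=0 .
\end{equation}
The second term is $\frac14\dv_w(\gamma\nabla_wU)$. So in the variables $(s,w)$ this is a locally uniformly elliptic equation in divergence form, and the bounded function $U$ is continuous across $w=0$. Hence $p_1$ is continuous near $0\in\C^2$. By symmetry so is $q_2$, and thus so is $\gamma$.

\emph{Step 3: smoothness.} Off $\{zw=0\}$, equation \eqref{eq:mixed} reads $\Phi_{z\bar z}+\gamma\Phi_{w\bar w}=0$. The function $\Phi$ is bounded. By its monotonicity and the bounds on $p_1$ and $q_2$, it is continuous on a small sphere about the origin.

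Since $\gamma$ is continuous, the linear Dirichlet problem on the ball with these boundary values has a solution $\Psi$, lying in $W^{2,a}_{\rm loc}$ for all $a<\infty$ \cite[Corollary 9.18]{GT}. Apply the maximum principle to $\pm(\Phi-\Psi)+\delta\log|zw|$ and let $\delta\to0$. This gives $\Phi=\Psi$, so $\Phi\in C^{1,\alpha}$. The coefficient $\gamma$ is a smooth function of $z\Phi_z$ and $w\Phi_w$. By Schauder theory, $\Phi$ is smooth.

\emph{Step 4: nondegeneracy.} The function $\psi=U/|z|^2$ is smooth, nonnegative and not identically zero. Regard it as a function on $\R^4\times\C$ by setting $|y|=|z|$. Then \eqref{eq:U} becomes
\[
 \Delta_y\psi+\dv_w(\gamma\nabla_w\psi)=0 .
\]
By the strong maximum principle, $\psi>0$. Hence $\Phi_{z\bar z}=-\lambda_1\psi<0$ on $z=0$. Symmetrically, $\Phi_{w\bar w}>0$ on $w=0$. The equation gives the remaining signs. The formula for the metric is $4g_\Sigma=-\Phi_{ss}\,ds^2+\Phi_{tt}\,dt^2$.
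\end{proof}

We now treat the sides and vertices of $P$. Let $X_k$ be the toric surface with rays $n_0,\dots,n_k$. It is the minimal resolution of $\C^2/\Z_k$, for the action with weights $(1,-1)$. Put $a_i=|z_i|^2=e^{-q_i}$. Let $\mathcal U\subset X_k$ be the open set consisting of $\{q\in Q\}$ and the points of the toric boundary with $a_1,a_2<1$. On $\{q\in Q\}$, the function $\phi=-u^*$ is a K\"ahler potential. Its moment map is a constant multiple of $p$, and its metric restricts to $4g_\Sigma$ on the real slice.

\begin{lem}\label{lem:sides}
The form $dd^c\phi$ extends to a K\"ahler form on $\mathcal U$, and $p$ identifies $\mathcal U/T^2$ with $\bar P$.
\end{lem}
\begin{proof}
In the chart of Lemma~\ref{lem:mixed}, we have $u^*=\Phi+\lambda_2tq_2$. Along $z=0$, the function $q_2$ vanishes at $w=0$ and has positive derivative in $|w|^2$. So $\phi$ is a smooth K\"ahler potential near the points with $a_1=0$ and $1-\delta<a_2<1$, for some $\delta>0$. The same holds with the indices exchanged. We compare $\phi$ with a global solution to reach the remaining points.

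Consider
\[
 \varrho=\log(a_1+a_2+A\,a_1a_2)+\log(1+a_1)+\log(1+a_2).
\]
This is a potential for a K\"ahler form on $(\mathbb P^1\times\mathbb P^1)\setminus\{(0,0)\}$. Choose $\gamma_1<\gamma_2<\gamma_3<\log2$ close to $\log2$, and take $A$ large. Then $\{\varrho\le\gamma_3\}$ is a compact subset of $\mathcal U$. The shell $\{\gamma_1\le\varrho\le\gamma_3\}$ meets the toric boundary only at points where $\phi$ is already known to be a smooth K\"ahler potential.

For large $A'$, define $\tilde\phi$ to be $\phi$ inside the shell and $A'(\varrho-\gamma_2)$ outside it. On the shell, take their regularized maximum. This is a smooth strictly convex function of $q\in\R^2$. Define $\tilde p$ by $\lambda_i\tilde p_i=-\partial\tilde\phi/\partial q_i$. By Lemma~\ref{lem:cont}, $u^*$ differs from $\min_{p\in\bar P}\langle p,\cdot\rangle$ by a bounded function on $Q$. It follows that $\tilde p$ is a diffeomorphism onto
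\[
 \tilde P=P\cap\{\lambda_ip_i<2A',\ i=1,2\}.
\]

Let $\bar X_k$ be the orbifold obtained by resolving the origin of $(\mathbb P^1\times\mathbb P^1)/\Z_k$. The polygon $\tilde P$ defines a K\"ahler class on it. Put
\[
 \upsilon=e^{-\tilde p_1-\tilde p_2}(dd^c\tilde\phi)^2 .
\]
Inside the shell, \eqref{eq:OT} shows that $\upsilon$ is a constant multiple of $|dz_1\wedge dz_2|^2$. This is smooth and positive on $X_k$, because the resolution is crepant. Elsewhere $\tilde\phi$ defines a smooth K\"ahler form. So $\upsilon$ is a smooth volume form on $\bar X_k$.

By Corollary~\ref{cor:CY}, the class contains a smooth toric K\"ahler form $dd^c\hat\phi$ for which $e^{-\hat p_1-\hat p_2}(dd^c\hat\phi)^2$ is a constant multiple of $\upsilon$. Both gradient maps $\hat p$ and $\tilde p$ push the normalization of $\upsilon$ to the normalization of $e^{-p_1-p_2}dp$ on $\tilde P$. By McCann's uniqueness theorem, $\hat p=\tilde p$. Hence $dd^c\phi=dd^c\hat\phi$ inside the shell, which proves the first claim.

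The second claim holds inside the shell because it holds for $\hat\phi$. On the rest of the two unbounded sides it follows from Lemma~\ref{lem:mixed}.
\end{proof}

The same lemma holds with $P$ and $Q$ exchanged.

\begin{proof}[Proof of Theorem~\ref{thm:exist2}]
Let $\bar\Sigma$ be the union of $\bar P$, $\bar Q$ and the two vertices given by Lemma~\ref{lem:mixed}, glued along $\Sigma$. It is compact. Indeed, suppose that both $p$ and $q$ diverge along a sequence. Monotonicity forbids $p_i,q_i\to\infty$ with the other two coordinates bounded. So along a subsequence, either $q_1,p_2\to\infty$ or $p_1,q_2\to\infty$, and the subsequence converges to one of the two vertices.

Thus $\bar\Sigma$ is a polygon with $k+l+2$ edges, labelled by $n_0,\dots,n_k,m_0,\dots,m_l$. Let $M$ be obtained from $\bar\Sigma\times\ft/2\pi\Lambda$ by collapsing the corresponding circles over the edges. Adjacent labels are part of a basis of $\Lambda$, and all the labels generate $\Lambda$. So $M$ is a closed simply connected $6$-manifold.

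By Lemmas~\ref{lem:mixed} and~\ref{lem:sides}, the boundary of $\bar\Sigma$ is covered by charts $(r_1,r_2)$, $r_i\ge0$, with the following two properties. The metric $g_\Sigma$ extends to a smooth metric that is invariant under $r_i\mapsto-r_i$. Also, for two adjacent labels $\nu_1,\nu_2$,
\[
 Y=\nu_1\log r_1+\nu_2\log r_2+Y_0(r_1^2,r_2^2),\qquad Y_0\ \text{smooth}.
\]

The null plane spanned by $\nu_1,\nu_2$ is complementary to $\fl$. So we can multiply each $r_i$ by a positive smooth function of $(r_1^2,r_2^2)$ to arrange that $Y_0$ takes values in $\fl$. We check that this is a change of coordinates up to the boundary. This is clear at a vertex, and at interior points it holds because $\Pi_-\cap\fl=0$. On the edge $r_1=0$, the vector $\partial_{r_2}Y$ is negative and orthogonal to $\nu_1$. It therefore does not lie in $\fl+\R\nu_1$, as required.

Let $\theta_1,\theta_2,\theta_\fl$ be the linear coordinates on $\ft=\R\nu_1\oplus\R\nu_2\oplus\fl$, and put $z_i=r_ie^{i\theta_i}$. Then $(z_1,z_2,\theta_\fl)$ are smooth local coordinates on $M$, and
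\[
 I(r_i\partial_{r_i})=\partial_{\theta_i}+r_i\partial_{r_i}Y_0 .
\]
So on the kernel of the smooth form $d\theta_\fl-d^cY_0$, the tensor $I$ is the lift of the standard complex structure of $\C^2$. Moreover,
\[
 g=|d\theta_\fl-d^cY_0|^2+\hat g ,
\]
where $\hat g$ is the invariant Hermitian metric on $\C^2$ that extends $g_\Sigma$. It is smooth by the reflection symmetry. Hence $g$ and $I$ extend smoothly to $M$. The same argument, with $\K Y$ and $\fr$, applies to $J$.

By Proposition~\ref{prop:local} and continuity, $(I,J,g)$ is generalized K\"ahler. By \eqref{eq:OT} and $\tau\in\fl$, we have $T=-2\tau$. So $\rho^{B,I}=0$. If $\K\tau\in\fr$, then $T'=-2\K\tau$ is constant, and $\rho^{B,J}=0$. Conversely, if $\rho^{B,J}=0$, then $T'$ is constant and \eqref{eq:T} holds. This gives $\K T=T'\in\fr$.

Finally, the holonomy of $\nabla^+$ lies in $\mathrm{SU}(3)$, so $M$ is spin. By Oh's theorem \cite{Oh}, a closed simply connected spin $6$-manifold with an effective $T^4$-action, whose orbit space has $e$ edges, is diffeomorphic to $M_{e-4}$.
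\end{proof}

\begin{ex}\label{ex:S3}
For $k=l=1$, the transport map is explicit: $e^{-p_i}+e^{-q_i}=1$ for $i=1,2$. The plane $\fl=\operatorname{span}\{n_0+m_0,\,n_1+m_1\}$ gives the product of round three-spheres of radii $\sqrt{\lambda_1}$ and $\sqrt{\lambda_2}$. Now take a positive vector $v\perp\tau,\K\tau$, and put $\fl=\operatorname{span}\{\tau,\,v+\delta\K\tau\}$ with $\delta\neq0$ small. This plane is positive and is not orthogonal to $\K\tau$. It gives an explicit generalized K\"ahler structure on $S^3\times S^3$ with $\rho^{B,I}=0$ and $\rho^{B,J}\ne0$. The same choice of $\fl$ works for all $k,l$, which proves Theorem~\ref{thm:C}.
\end{ex}

\subsection{Proof of the classification}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:cover} gives three cases. They are mutually exclusive for topological reasons. The structures in case (0) descend to $\mathrm{SU}(2)\times T^3$.

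In case (1), Theorem~\ref{thm:struct1} identifies $S$ and $(N,\eta_I)$. By Theorem~\ref{thm:exist1}, the K\"ahler class determines $g_K$ up to the $\C^*$-action. Scaling $g_K$ does not change $g$, and $J$ is determined by $g,I,F$ and the sign $c$. Conversely, Theorem~\ref{thm:exist1} gives a solution in every K\"ahler class. It has $R>0$ by Proposition~\ref{prop:positive}. So Theorem~\ref{thm:Br} applies to $S^1\times N\to S$, with the connection \eqref{eq:eta}.

In case (2), Theorem~\ref{thm:struct2} produces the parameters. By Theorem~\ref{thm:exist2} they determine the structure, and every choice of them occurs. The resulting structures have $H\ne0$, since $A$ is not constant, and they are compact and simply connected. So they have $r=2$ by Proposition~\ref{prop:cover}.
\end{proof}

\end{document}
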